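\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sc}{\mathcal S}
\newcommand{\En}{\mathcal E}
\newcommand{\Po}{\mathcal P}
\newcommand{\X}{\mathcal X}
\newcommand{\FL}{\mathcal F\ell}
\newcommand{\lm}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\m}{\mathfrak m}
\newcommand{\HM}{\mathsf M}
\newcommand{\one}{\mathbf 1}
\newcommand{\wto}{\rightharpoonup}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Sharp wellposedness of the renormalized defocusing\\
mKdV equation on the circle}
\author{Claude}
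\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the renormalized defocusing mKdV equation is globally
$C^0$-wellposed in $H^s(\T,\R)$ for all $s\ge-1/2$, with no restriction on the
size of the data. This includes the scaling critical space $H^{-1/2}$. All
solutions are almost periodic in time. The range is optimal: for $s<-1/2$ the
solution map is discontinuous at a dense set of smooth data. For the proof we
construct angle variables on $H^{-1/2}$, show that together with the spectrum
and the mean they determine the potential, and extend the renormalized
frequencies to $H^{-1/2}$ by an energy estimate for the half Laplacian on the
spectral gaps.
\end{abstract}

\section{Introduction}

We study real valued solutions on $\T=\R/\Z$ of the defocusing mKdV equation
\begin{equation}\label{mkdv}
 \partial_tu=-\partial_x^3u+6u^2\partial_xu
\end{equation}
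and of the renormalized equation, called mKdV$_\#$,
\begin{equation}\label{rmkdv}
 \partial_tu=-\partial_x^3u+6\Big(u^2-\int_0^1u^2\,dx\Big)\partial_xu .
\end{equation}
Let $H^s=H^s(\T,\R)$ carry the norm
$\|u\|_s^2=\sum_n(1+|n|)^{2s}|\hat u_n|^2$, and write $[u]=\hat u_0$.
By Kappeler and Topalov \cite{KT}, the two equations define continuous flows
$\Sc,\Sc^\#\colon\R\times L^2\to L^2$. They are related by
\begin{equation}\label{gauge}
 \Sc(t)u=(\Sc^\#(t)u)(\,\cdot+6t\|u\|_0^2).
\end{equation}
Kappeler and Molnar \cite{KM} proved that mKdV$_\#$ is $C^0$-wellposed in the
Fourier Lebesgue spaces $\FL^p$, $2<p<\infty$, locally in time for all data
and globally for small data. They also showed that $\Sc$ has no continuous
extension to any point of $\FL^p\setminus L^2$.

We use their notion of solution. A continuous curve in $H^s$ starting at $u$
is a \emph{solution} if, whenever smooth data converge to $u$ in $H^s$, the
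corresponding smooth solutions converge to the curve in $H^s$ at each time.
The equation is \emph{globally $C^0$-wellposed} in $H^s$ if all data have
global solutions and the solution map $H^s\to C([-T,T],H^s)$ is continuous
for each $T>0$.

\begin{thm}\label{main}
Let $-1/2\le s<0$.
\begin{enumerate}
\item[(i)] The mKdV$_\#$ equation is globally $C^0$-wellposed in $H^s$. More
precisely, $\Sc^\#$ extends uniquely to a continuous flow
$\R\times H^s\to H^s$.
\item[(ii)] Each solution is an almost periodic function $\R\to H^s$, and
\[
 \sup_{t\in\R}\|\Sc^\#(t)u\|_s\le C(s,\|u\|_{-1/2})\|u\|_s .
\]
\item[(iii)] For $t\ne0$, the map
$\Sc(t)\colon(C^\infty,\|\cdot\|_s)\to\mathcal D'(\T)$ has no limit at any
nonconstant $u\in H^s$.
\end{enumerate}
\end{thm}

The space $H^{-1/2}$ is critical for the scaling of mKdV. Every $\FL^p$ with
$p<\infty$ embeds into it, so the flow of Theorem~\ref{main} extends the
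solutions of \cite{KM}. The Fourier coefficients of the data may now be
unbounded. No further improvement is possible in the Sobolev scale.

\begin{thm}\label{sharp}
Let $s<-1/2$ and $t\ne0$. The map
$\Sc^\#(t)\colon(C^\infty,\|\cdot\|_s)\to\mathcal D'(\T)$ is discontinuous at
every nonconstant finite gap potential. Since these potentials are dense,
mKdV$_\#$ is not $C^0$-wellposed, even locally in time, on any nonempty open
subset of $H^s$.
\end{thm}

Our arguments use selfadjointness of the Lax operator, and we make no claim
about the focusing equation.

\paragraph{Related results}
Wellposedness on the circle for $s\ge1/2$ goes back to \cite{Bo,CKSTT}. For
$s\ge0$ it is due to \cite{KT}, and Forlano \cite{Fo} gave a second proof that
includes the focusing case. Molinet \cite{Mo} proved that \eqref{mkdv} is
illposed for $s<0$, by showing discontinuity at smooth nonconstant data. The
question of existence at negative regularity, with and without
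renormalization, is studied by Schippa \cite{Sch}. In the Fourier Lebesgue
scale, Oh and Wang \cite{OW} complemented \cite{KM} by global in time bounds
in $\FL^p$ for large data; see also \cite{Ch}. A priori bounds in $H^s$ for
$s>-1/2$ were obtained by Killip, Vi\c san, and Zhang \cite{KVZ} and, on the
line, by Koch and Tataru \cite{KoT}. On the line, Harrop-Griffiths, Killip,
and Vi\c san \cite{HKV} proved wellposedness for $s>-1/2$. Their proof uses
local smoothing, which fails on the circle. To our knowledge, wellposedness of
\eqref{rmkdv} was not known in any $H^s(\T)$ with $s<0$.

The closest work in method, besides \cite{KM}, is the recent preprint of Deya
\cite{De}. It constructs an almost surely defined flow for the renormalized
defocusing NLS equation with white noise data, also by means of spectral
coordinates.

\paragraph{Method of proof}
As in \cite{KM}, we extend to rough potentials both a set of coordinates which
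linearize the flow and the corresponding frequencies. In $\FL^p$ the spectral
gaps of the Lax operator lie in uniformly separated discs. In $H^s$, $s<0$,
their lengths $\gamma_n$ can be unbounded and there are no such discs. We
therefore replace spectral asymptotics by potential theory in the complement
of the spectrum. We do not need the coordinates to be a local diffeomorphism.
Isospectral sets turn out to be compact, so continuity and injectivity
suffice.

The discriminant $\Delta$ and the gap lengths $\gamma_n$ of $u\in H^{-1/2}$
are defined in Section~\ref{s:prel}. Throughout, \emph{weakly continuous}
means sequentially continuous for the weak topology of $H^{-1/2}$. The space
$\mathcal O(\C)$ of entire functions carries the topology of locally uniform
convergence.

\begin{thm}\label{coord}
For $n\ge1$, the angle $\theta_n\in\R/2\pi\Z$ given by \eqref{angle} is well
defined and weakly continuous on $\{u\in H^{-1/2}:\gamma_n>0\}$. Put
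$z_n=\gamma_ne^{i\theta_n}$ on this set and $z_n=0$ elsewhere. Then
\[
 \Psi\colon H^{-1/2}\to\R\times\mathcal O(\C)\times\C^{\mathbb N},\qquad
 u\mapsto([u],\Delta,(z_n)_{n\ge1}),
\]
is one-to-one and, for the product topology on the target, weakly continuous.
\end{thm}

\begin{thm}\label{freq}
For $n\ge1$ there is a norm continuous real function $\omega_n^\#$ on
$\{u\in H^{-1/2}:\gamma_n>0\}$, depending only on $\Delta$, such that
\[
 \theta_n(\Sc^\#(t)u)=\theta_n(u)+t\,\omega_n^\#(u)
\]
for every finite gap potential $u$ in this set.
\end{thm}

Several ideas are borrowed. The angles are the Abel map, written with harmonic
measures as in Sodin and Yuditskii \cite{SY}; see \cite{LL} for its use with
almost periodic mKdV data. Injectivity is proved with a Liouville argument and
de Branges' uniqueness theorem, a combination that also appears in \cite{De}.
The formula for the finite gap frequencies is that of \cite{KM}, and so is the
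idea of gaining decay by subtracting an exact differential. Recovering Sobolev
norms from a conserved quantity at dyadic spectral parameters is taken from
\cite{KVZ}. For related uses of canonical systems and of Dirichlet integrals
of the quasimomentum see \cite{BD} and \cite{Ko}. The main new steps are the
bounds at critical regularity in Proposition~\ref{AQ} and Lemma~\ref{sum}, the
frequency estimate in Proposition~\ref{key}, and the construction in
Section~\ref{s:sharp}.

\section{Preliminaries}\label{s:prel}

Unless stated otherwise, constants in $\lesssim$ may depend on an upper bound
for $\|u\|_{-1/2}$ and on the index $n$ of the angle under consideration. The
letter $N$ denotes a dyadic number $1,2,4,\dots$. We write $\Po f$ for the
Poisson extension of a function $f$ on $\R$ to the upper half plane $\C_+$.
The operator $\Lambda=|\partial|$ on $\R$, its quadratic form $\En$, and the
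class $\X$ on which we use them are described in Appendix~\ref{a:half}.

For $u\in H^{-1/2}$ let $W\in H^{1/2}$ be the primitive of $u-[u]$ with mean
zero. By Lemma~\ref{exp}, $e^{\pm2W}\in L^2$. Hence the system
\begin{equation}\label{sys}
 Y_1'=[u]Y_1+\lm e^{-2W}Y_2,\qquad Y_2'=-[u]Y_2-\lm e^{2W}Y_1
\end{equation}
has integrable periodic coefficients. Let $M(\lm)$ be its monodromy matrix
over $[0,1]$. It is entire of exponential type, real on $\R$, and has
determinant one. Its diagonal entries are even in $\lm$ and the others are
odd. The \emph{discriminant} and the \emph{Lyapunov exponent} are
\[
 \Delta(\lm)=\operatorname{tr}M(\lm),\qquad
 v(\lm)=\log(\text{spectral radius of }M(\lm)).
\]
If $u_j\wto u$, then $W_j\to W$ in $L^2$ while $e^{\pm2W_j}$ stays bounded in
$L^2$. So $e^{\pm2W_j}\to e^{\pm2W}$ in $L^1$. Thus $M$, $\Delta$, and $v$
depend weakly continuously on $u$, locally uniformly in $\lm$.

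For smooth $u$, the functions $y_1=e^WY_1$ and $y_2=e^{-W}Y_2$ solve the
Zakharov--Shabat system in the form
\begin{equation}\label{zs}
 y_1'=uy_1+\lm y_2,\qquad y_2'=-uy_2-\lm y_1 .
\end{equation}
In particular $-y_1''+qy_1=\lm^2y_1$, where $q=u'+u^2$. The operator
$-\partial^2+q$ is nonnegative, and the classical theory of Hill's equation
\cite{Ma} gives the following.
\begin{enumerate}
\item[(S1)] The zeros of $\Delta^2-4$ are real. With multiplicities they form
a sequence
\[
 \dots\le\lm_{n-1}^+<\lm_n^-\le\lm_n^+<\lm_{n+1}^-\le\dots,\qquad
 \lm_{-n}^\mp=-\lm_n^\pm,\quad\Delta(\lm_n^\pm)=2(-1)^n .
\]
The set $E=\Delta^{-1}([-2,2])\subset\C$ is the union of the \emph{bands}
$[\lm_n^+,\lm_{n+1}^-]$.
\item[(S2)] The zeros of $M_{12}$ are simple. They consist of one point
$\mu_n=-\mu_{-n}$ in each \emph{gap} $G_n=[\lm_n^-,\lm_n^+]$.
\item[(S3)] $v(\lm)\ge|\Im\lm|$, and $v(\xi+iy)$ is nondecreasing in $y\ge0$
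for $\xi\in\R$.
\end{enumerate}
These statements hold for all $u\in H^{-1/2}$. Indeed, (S3) passes to the
limit. It shows that the even function $\Delta^2-4$ of exponential type is not
a polynomial, so it has infinitely many zeros. Hurwitz's theorem then gives
(S1) and (S2); bands cannot collapse because $\Delta$ takes different values
at their ends. The same theorem shows that $\lm_n^\pm$, $\mu_n$, and
$\gamma_n=\lm_n^+-\lm_n^-$ are weakly continuous. In particular each of them
is bounded on balls. We call $G_n$ \emph{open} if $\gamma_n>0$.

Define signs $\ep_n=\ep_{-n}\in\{\pm1\}$ by
\begin{equation}\label{sign}
 M_{22}(\mu_n)=1/M_{11}(\mu_n)=(-1)^ne^{\ep_nv(\mu_n)} .
\end{equation}
The choice is arbitrary if $\mu_n\in E$. We call $(\mu_n,\ep_n)_{n\ge1}$ the
\emph{Dirichlet data}.

The function $v$ is continuous on $\C$, zero on $E$, positive and harmonic off
$E$, and symmetric in both axes. The \emph{quasimomentum} $k$ is the
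holomorphic function on $\C_+$ with $\Im k=v$ and $\Re k=0$ on the imaginary
axis. It satisfies $\Delta=2\cos k$. So $\sin k$ is real on the bands and
imaginary on the gaps.

A \emph{finite gap potential} is an element of $L^2$ with finitely many open
gaps. We use the following known facts about them.
\begin{enumerate}
\item[(F1)] Finite gap potentials are smooth and dense in $L^2$. The flow
$\Sc^\#$ preserves their mean and their discriminant. See \cite{GK} and
\cite[Sections 6 and 7]{KM}.
\item[(F2)] The function $k$ is univalent on $\C_+$ and continuous up to $\R$,
with square root behaviour at the ends of open gaps. The function
$a=\Re k|_\R$ is nondecreasing and equals $n\pi$ on $G_n$. On an open gap, $v$
first increases and then decreases. Let $\HM(z)$ be the monodromy matrix of
$-y''+qy=zy$ in the variables $(y,y')$. Then, uniformly as $|\lm|\to\infty$ in
$\C_+$,
\begin{equation}\label{asym}
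 k=\lm-\frac{\|u\|_0^2}{2\lm}+O(\lm^{-3}),\qquad
 \frac{\lm\,\HM_{12}(\lm^2)}{\sin k}=1+\frac{q(0)}{2\lm^2}+O(\lm^{-4}).
\end{equation}
See \cite{Ma,GH}. The second formula is the expansion of the diagonal Green's
function.
\item[(F3)] The mean of a finite gap potential and its \emph{heights}
$\max_{G_m}v$, $m\ge1$, can be prescribed as any real number and any finitely
supported nonnegative sequence. They determine $\Delta$. The Dirichlet data
can then be prescribed arbitrarily in the gaps.
\end{enumerate}
Fact (F3) is the Marchenko--Ostrovskii theorem \cite{MO,Ma} for $q$. Given the
desired mean $c$, one fixes the additive constant in $q$ so that
$-\partial^2+q\ge0$ and $\Delta(0)=2\cosh c$. Then $u=y'/y$, where $y$ is the
positive Floquet solution at energy zero with multiplier $e^c$.

\section{The Lyapunov exponent $v$}

For $\ka\ge1$ put
\[
 A(\ka)=v(i\ka)-\ka,\qquad
 Q(\ka)=\sum_{m\in\Z}\frac{\ka|\hat u_m|^2}{\ka^2+\pi^2m^2}.
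\]
Note that $Q(\ka)\le C\|u\|_{-1/2}^2$. With constants depending only on $s$,
\begin{equation}\label{norm}
 \|u\|_s^2\simeq\sum_NN^{2s+1}Q(N),\qquad -1/2\le s<0 .
\end{equation}

\begin{prop}\label{AQ}
For $u\in H^{-1/2}$ and $\ka\ge1$,
\[
 A(\ka)\lesssim Q(\ka),\qquad Q(\ka)\le C\big(A(\ka)+A(\ka)^2\big),
\]
where $C$ is an absolute constant.
\end{prop}

\begin{proof}
By continuity we may take $u$ smooth. At $\lm=i\ka$, the pair
$(f_1,f_2)=(y_1,iy_2)$ solves $f_1'=uf_1+\ka f_2$, $f_2'=-uf_2+\ka f_1$. The
monodromy matrix of this system has positive entries. By the
Perron--Frobenius theorem there is a positive solution with multiplier
$e^{v(i\ka)}$. The function $r=\log(f_1/f_2)$ is periodic, and
$(\log f_1f_2)'=2\ka\cosh r$. Therefore
\[
 r'+2\ka\sinh r=2u,\qquad A(\ka)=\ka\int_0^1(\cosh r-1)\,dx .
\]
Let $\rho=2(\partial+2\ka)^{-1}u$. Then $Q(\ka)=\ka\|\rho\|_0^2$ and
$\|\rho\|_{1/2}\le C\|u\|_{-1/2}$.

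The difference $d=r-\rho$ satisfies $d'=2\ka(\rho-\sinh r)$, so
$\int d\sinh r=\int d\rho$. Since $d^2\le d(\sinh r-\sinh\rho)$, this gives
$\|d\|_0\le\|\sinh\rho-\rho\|_0\le\|\sinh\rho\|_0$. By convexity,
$\cosh r\le\cosh\rho+d\sinh r$. With Lemma~\ref{exp} we obtain
\[
 \frac{A(\ka)}\ka\le\int(\cosh\rho-1)+\int d\rho
 \le2\|\sinh\rho\|_0^2\lesssim\|\rho\|_0^2 .
\]

For the second inequality write
$\rho=r+2\ka(\partial+2\ka)^{-1}(\sinh r-r)$. The operator
$2\ka(\partial+2\ka)^{-1}$ has norm $1$ on $L^2$ and norm at most $C\sqrt\ka$
from $L^1$ to $L^2$. Moreover $|\sinh r-r|$ is at most $|r|$ where $|r|\le1$,
and at most $C(\cosh r-1)$ elsewhere. Hence
$\|\rho\|_0\le2\|r\|_0+C\ka^{-1/2}A(\ka)$. Finally
$\|r\|_0^2\le2A(\ka)/\ka$.
\end{proof}

\begin{cor}\label{compact}
Let $-1/2\le s<0$. If $u\in H^s$ and $\tilde u\in H^{-1/2}$ have the same
discriminant, then $\|\tilde u\|_s\le C(s,\|u\|_{-1/2})\|u\|_s$. As $u$ ranges
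over a compact subset of $H^s$, all such $\tilde u$ lie in a compact subset of
$H^s$.
\end{cor}

\begin{proof}
The two potentials have the same function $A$, and $A\lesssim1$. So
$Q(N,\tilde u)\lesssim Q(N,u)$ for all $N$, and \eqref{norm} gives the bound.
By Dini's theorem the tails of the series \eqref{norm} tend to zero uniformly
on compact sets. Hence $\sum_{|m|\ge N}|m|^{2s}|\hat{\tilde u}_m|^2\to0$
uniformly as $N\to\infty$.
\end{proof}

The function $v$ is positive and harmonic in $\C_+$, continuous up to $\R$,
and $v(i\ka)/\ka\to1$. Consequently
\begin{equation}\label{poisson}
 v=\Im\lm+\Po v\ \text{ on }\C_+,\qquad
 A(\ka)=\frac1\pi\int_\R\frac{\ka\,v(\xi)}{\ka^2+\xi^2}\,d\xi .
\end{equation}
For a finite gap potential, $v|_\R\in\X$, and the Cauchy--Riemann equations
give
\begin{equation}\label{torsion}
 a'=1-\Lambda v,\qquad \Lambda v=1\ \text{ on }\R\setminus E .
\end{equation}

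\begin{lem}\label{vbounds}
For $u\in H^{-1/2}$ the following hold.
\begin{enumerate}
\item[(i)] $\int_{-8N}^{8N}v\,d\xi\lesssim NA(N)$ and
$\int_\R v(\xi)(1+|\xi|)^{-1}d\xi\lesssim1$.
\item[(ii)] $v(\xi)^2\lesssim NA(N)\lesssim N$ for real $|\xi|\le8N$, and
$v(\lm)\lesssim1+|\lm|$ on $\C$.
\item[(iii)] $m\lesssim1+\lm_m^-$ uniformly in $m\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Use \eqref{poisson} and $\sum_NA(N)\lesssim\sum_NQ(N)\lesssim1$.

(ii) For $|\xi|\le8N$ and $0<y\le N$, (S3) and a comparison of Poisson kernels
give
\[
 v(\xi)\le v(\xi+iy)\le y+CNA(N)/y .
\]
For the first claim let $y$ be a small multiple of $(NA(N))^{1/2}$. For the
second take $y=N\simeq1+|\lm|$ and use (S3) again.

(iii) The function $\Delta$ has at least $m$ zeros in $(0,\lm_m^-)$. Since
$\Delta(0)\ge2$ and $|\Delta|\le2e^v$, the claim follows from (ii) and
Jensen's formula.
\end{proof}

The next estimate does not follow from the pointwise bound on $v$.

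\begin{lem}\label{sum}
For $u\in H^{-1/2}$, uniformly in $\ka\ge1$,
\[
 \sum_{m\in\Z}\frac{\ka\,v(\mu_m)}{\ka^2+\mu_m^2}\lesssim1 .
\]
\end{lem}

\begin{proof}
By Fatou's lemma it suffices to treat finite gap potentials. Put
$p(\xi)=\ka/(\ka^2+\xi^2)$ and $f(\xi)=\Po v(\xi+i)$. By (S3) and Harnack's
inequality, $v(\mu_m)\lesssim1+f(\xi)$ if $|\xi-\mu_m|\le1$. By
\eqref{torsion}, $\Po a'(\xi+i)=1-\Lambda f(\xi)$. As $a'\ge0$, it follows
that
\[
 \#\{m:|\mu_m-\xi|\le1\}\le1+\frac{a(\xi+1)-a(\xi-1)}\pi
 \le2\,(2-\Lambda f(\xi)).
\]
So the sum is at most a constant times
\[
 \int p\,(1+f)(2-\Lambda f)\,d\xi
 \le2\pi+2\pi A(\ka+1)-\int\big(f+\tfrac12f^2\big)\Lambda p\,d\xi ,
\]
where we used \eqref{cordoba}. Now
$|\Lambda p|=|\partial_\ka p|\le(1+\xi^2)^{-1}$, and $f\lesssim1+|\xi|$ by
Lemma~\ref{vbounds}(ii). The last integral is therefore bounded in modulus by
a constant times
\[
 \int\frac{f(\xi)}{1+|\xi|}\,d\xi\lesssim\int\frac{v(\xi)}{1+|\xi|}\,d\xi
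 \lesssim1 .\qedhere
\]
\end{proof}

\section{Estimates of harmonic measures and Green's functions}

The following lemma is a bound of boundary Harnack type; compare \cite{BKK}.
It requires no information on the lengths of the bands.

\begin{lem}\label{decay}
Let $L\ge1$. Let $f\colon\{|\lm|\ge L\}\to[0,1]$ be continuous, zero on $E$,
and harmonic on $\{|\lm|>L\}\setminus E$. Then, uniformly in $L$,
\[
 \int_{|\xi|\ge L}f\,d\xi\lesssim L,\qquad
 f(\xi)\lesssim L\,\frac{v(\xi)}{\xi^2}\quad\text{for real }|\xi|\ge4L .
\]
\end{lem}

\begin{proof}
Fix a real $\xi$ with $|\xi|\ge2L$. Let $D$ be the disc of radius $r=|\xi|/2$
about $\xi$. The function
\[
 \lm\mapsto r^{-2}\Re\big((\lm-\xi)^2\big)+2r^{-1}v(\lm)
\]
is harmonic on $D\setminus E$ and nonnegative on $E$. It is at least $1$ on
$\partial D$, because $v\ge|\Im\lm|$. By the maximum principle,
\begin{equation}\label{barrier}
 f(\xi)\le\frac{4v(\xi)}{|\xi|}\sup_Df .
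\end{equation}
Together with Lemma~\ref{vbounds}(i) this proves the first claim.

Let $f_0=f$ on $\R\setminus[-L,L]$ and $f_0=2$ on $[-L,L]$. Then $\Po f_0\ge1$
on the upper half of the circle $|\lm|=L$. Hence $f\le\Po f_0$ on the part of
$\C_+$ outside this circle. The same argument applies in the lower half plane.
Thus $f$ has integral $\lesssim L$ over each horizontal line. Since $f$ is
subharmonic, averaging over the disc of radius $|\lm|/2$ about $\lm$ gives
$f(\lm)\lesssim L/|\lm|$ for $|\lm|\ge2L$. Insert this in \eqref{barrier}.
\end{proof}

Suppose $n\ge1$ and $\gamma_n>0$. Let $h_n$ be the harmonic measure of
$E\cap[-\lm_n^-,\lm_n^-]$ in $\C\setminus E$. It is the unique bounded
continuous function on $\C$ that is harmonic off $E$, equals $1$ on
$E\cap[-\lm_n^-,\lm_n^-]$, and vanishes on the rest of $E$. It is symmetric in
both axes. By Lemma~\ref{decay} with $L=1+\lm_n^+$,
\begin{equation}\label{hdecay}
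 \|h_n\|_{L^1(\R)}\lesssim1,\qquad
 h_n(\xi)\lesssim v(\xi)/\xi^2\quad\text{for }|\xi|\ge4(1+\lm_n^+).
\end{equation}
For a finite gap potential, $h_n|_\R\in\X$, and the symmetry gives
\begin{equation}\label{hharm}
 \Lambda h_n=0\ \text{ on }\R\setminus E .
\end{equation}

\begin{lem}\label{hcont}
If $u_j\wto u$ and $\gamma_n(u)>0$, then $h_n(\cdot,u_j)\to h_n(\cdot,u)$
locally uniformly on $\C$.
\end{lem}

\begin{proof}
Write $E_j=E(u_j)$ and $f_j=h_n(\cdot,u_j)$, and fix $L>0$. Since the band
edges converge, there is $\delta>0$ with the following property for large $j$.
Each $\xi\in E_j\cap[-L,L]$ is an endpoint of a segment of length $\delta$ in
$E_j$, and $f_j$ is constant on $E_j\cap[\xi-\delta,\xi+\delta]$. Comparison
with harmonic measure in a slit disc gives
$|f_j(\lm)-f_j(\xi)|\le C(|\lm-\xi|/\delta)^{1/2}$. Together with interior
gradient estimates, this makes $(f_j)$ locally equicontinuous. Every limit has
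the properties that characterize $h_n(\cdot,u)$.
\end{proof}

Let $g(\lm,\mu)$ be the Green's function of $\C\setminus E$, with singularity
$-\log|\lm-\mu|$. We set it equal to zero if one of its arguments is in $E$.

\begin{lem}\label{green}
The tails of the series $\sum_mg(\lm,\mu_m)$ tend to zero locally uniformly in
$\lm\in\C$. Moreover $\sum_mg(i\ka,\mu_m)\lesssim1$ for $\ka\ge1$.
\end{lem}

\begin{proof}
The function $g$ is dominated by the Green's function of the complement of one
band. So it is bounded on $\{|\lm|\le L\}\times\{|\mu|\ge2L\}$. By
Lemma~\ref{decay}, $g(\lm,\mu_m)\le C_{L,u}\,v(\mu_m)/\mu_m^2$ for
$|\lm|\le L$ and large $|m|$. Lemma~\ref{sum} gives the first claim.

For the second claim consider
\[
 \log\Big|\frac{\lm+i\ka}{\lm-i\ka}\Big|+\frac2\ka\big(v(\lm)-\Im\lm\big),
 \qquad\Im\lm\ge0 ,
\]
and extend it evenly to the lower half plane. It is nonnegative. Its upward
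normal derivative at $\xi\in\R\setminus E$ is
$2\ka/(\ka^2+\xi^2)-2/\ka\le0$. Hence it is superharmonic off $E$ and
dominates $g(i\ka,\cdot)$. This gives $g(i\ka,\xi)\le2v(\xi)/\ka$ on $\R$. It
also gives $g(i\ka,\cdot)\lesssim1$ on the circle $|\lm-i\ka|=\ka/2$, and so
everywhere outside this circle. For $|\xi|\ge8\ka$ we can thus apply
Lemma~\ref{decay} with $L=2\ka$. Altogether
\[
 g(i\ka,\xi)\lesssim\frac{\ka\,v(\xi)}{\ka^2+\xi^2},\qquad\xi\in\R ,
\]
and Lemma~\ref{sum} finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{coord}}

For $n\ge1$ with $\gamma_n>0$ define
\begin{equation}\label{angle}
 \theta_n=\pi\sum_{m\ge1}\ep_mh_n(\mu_m)\mod2\pi .
\end{equation}
If $\mu_m\in E$, then $h_n(\mu_m)\in\{0,1\}$, so the choice of $\ep_m$ does
not matter.

\begin{lem}\label{thcont}
The angle $\theta_n$ is well defined and weakly continuous on
$\{\gamma_n>0\}$.
\end{lem}

\begin{proof}
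By \eqref{hdecay} and Lemma~\ref{vbounds},
$h_n(\mu_m)\lesssim\mu_m^{-3/2}\lesssim m^{-3/2}$ for large $m$, uniformly on
balls. So it suffices to consider one term. By Lemma~\ref{hcont},
$h_n(\mu_m)$ is weakly continuous. Let $u_j\wto u$. If $\mu_m(u)\notin E(u)$,
then $\ep_m(u_j)=\ep_m(u)$ for large $j$ by \eqref{sign}. Otherwise
$h_n(\mu_m)$ tends to $0$ or $1$, and the sign is irrelevant modulo $2\pi$.
\end{proof}

For $\lm\in\C_+$ let $Y^\pm$ be the Floquet solutions of \eqref{sys} with
multipliers $e^{\pm ik}$. They decay at $\pm\infty$. Every solution satisfies
\[
 \big(\Im Y_2\overline{Y_1}\big)'
 =-\Im\lm\,\big(e^{2W}|Y_1|^2+e^{-2W}|Y_2|^2\big).
\]
Hence $\pm\Im(Y_2^\pm/Y_1^\pm)>0$ at every $x$. Put
\begin{equation}\label{weyl}
 \m_\pm=\frac{Y_2^\pm(0)}{Y_1^\pm(0)}=\frac{e^{\pm ik}-M_{11}}{M_{12}},\qquad
 \m_0=\frac{-1}{\m_+-\m_-}=\frac{iM_{12}}{2\sin k}.
\end{equation}
Then $\m_+$, $-\m_-$, and $\m_0$ are Herglotz functions, that is, holomorphic
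maps of $\C_+$ into itself.

\begin{lem}\label{mgrowth}
As $\ka\to\infty$, $\m_+(i\ka)=o(\ka)$ and $\m_0(i\ka)=o(\ka)$.
\end{lem}

\begin{proof}
At $\lm=i\ka$ the system is real in the variables $(Y_1,iY_2)$, and its
multipliers are real. So $\zeta=-i\ka Y_2^+/Y_1^+$ is real and positive. It
solves $\zeta'=-2[u]\zeta+e^{-2W}\zeta^2-\ka^2e^{2W}$. Therefore
\[
 (\arctan\zeta)'\le|[u]|+e^{-2W}-\frac{\ka^2e^{2W}}{1+\zeta^2}.
\]
Suppose $\zeta(0)$ stays bounded along a sequence $\ka\to\infty$. Dropping the
last term, we see that $\zeta$ stays bounded on a fixed interval $[0,\delta]$.
The last term then forces $\arctan\zeta(\delta)\to-\infty$, which is absurd.
Thus $\ka|\m_+(i\ka)|=\ka\Im\m_+(i\ka)\to\infty$. Since
$|\m_0|\le1/\Im\m_+$, the second claim follows. Replacing $u$ by $-u$ replaces
$(Y_1,Y_2)$ by $(Y_2,-Y_1)$, and hence $\m_+$ by $-1/\m_+$. This gives the
first claim.
\end{proof}

In the next two statements, a tilde marks quantities belonging to $\tilde u$.

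\begin{prop}\label{abel}
If $\Psi(u)=\Psi(\tilde u)$, then $\mu_m=\tilde\mu_m$ for all $m\ge1$, and
$\ep_m=\tilde\ep_m$ whenever $\mu_m\notin E$.
\end{prop}

\begin{proof}
The objects $E$, $k$, $g$, and $h_n$ are the same for both potentials. By
Lemma~\ref{green} we can define
\[
 U(\lm)=\sum_{m\ne0}\ep_m\,g(\lm,\mu_m).
\]
It is symmetric in both axes. Let $U^*$ be its harmonic conjugate in $\C_+$
that vanishes on the imaginary axis. The even function $b=M_{12}/\lm$ is
positive on that axis, since $b(0)>0$ and its zeros are real. Let $\sqrt b$ be
the root on $\C_+$ that is positive there, and set
\[
 F_\pm=\sqrt b\;e^{\pm(U+iU^*)/2},\qquad
 X=\frac{F_+\tilde F_--F_-\tilde F_+}{\sin k}.
\]
We show that $X$ is entire, and then that it vanishes.

\emph{Boundary values.} Inside a band, $\sqrt b\sqrt{\tilde b}$ and $\sin k$
are real and $U=\tilde U=0$. So $X$ is imaginary there. Inside $G_0$ the
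functions $F_\pm$, $\tilde F_\pm$ are real and $\sin k$ is imaginary, so $X$
is again imaginary.

Now let $\xi\ne\mu_n,\tilde\mu_n$ be an interior point of $G_n$, $n\ge1$. For
$\mu\notin E$, the distributional Laplacian of $g(\cdot,\mu)$ is $2\pi$ times
harmonic measure at $\mu$, minus $2\pi\delta_\mu$. So for $m\ge1$ the outward
flux of $g(\cdot,\mu_m)+g(\cdot,-\mu_m)$ through the circle $|\lm|=\xi$ equals
$4\pi(h_n(\mu_m)-\one_{\mu_m<\xi})$. This also holds if $\mu_m\in E$, when
both quantities vanish. Each quadrant carries a quarter of the flux. Hence
\[
 U^*(\xi)=-\pi\sum_{m\ge1}\ep_m\big(h_n(\mu_m)-\one_{\mu_m<\xi}\big),\qquad
 \arg\sqrt b\,(\xi)=-\frac\pi2\sum_{m\ge1}\one_{\mu_m<\xi}.
\]
It follows that $\arg F_\pm(\xi)=\mp\theta_n/2$ modulo $\pi$. Since
$\theta_n=\tilde\theta_n$ modulo $2\pi$, the numerator of $X(\xi)$ is real,
and $X(\xi)$ is imaginary.

Finally, $X$ is imaginary on the imaginary axis. By reflection, $X$ extends to
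an even holomorphic function on the complement of the discrete set
$\{\lm_m^\pm,\mu_m,\tilde\mu_m:m\in\Z\}$.

\emph{Singularities.} The functions $|F_\pm|^2=|b|e^{\pm U}$ are locally
bounded, because $b$ vanishes at each logarithmic singularity of $U$. So $X$
is bounded near interior points of gaps. At an endpoint of an open gap it is
$O(|\lm-\lm_m^\pm|^{-1/2})$. At a collapsed gap $G_m$, $m\ne0$, the functions
$b$, $\tilde b$, and $\sin k$ all vanish to first order, so $X$ is bounded. If
$G_0$ is collapsed, $X$ has at most a simple pole at $0$, and evenness
excludes it. Thus $X$ is entire.

\emph{Growth.} By \eqref{weyl},
$\sqrt b\sqrt{\tilde b}/\sin k$ is a constant multiple of
$\sqrt{\m_0\tilde\m_0}/\lm$. In $\C_+$, the functions $U$ and $\tilde U$ are
differences of nonnegative harmonic functions. Hence $X$ is of bounded type in
$\C_+$, and by symmetry in the lower half plane. By Lemmas~\ref{green}
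and~\ref{mgrowth},
\[
 |X(\pm i\ka)|\le C\ka^{-1}|\m_0(i\ka)\tilde\m_0(i\ka)|^{1/2}\to0 .
\]
Lemma~\ref{krein} gives $X=0$.

Therefore $F_+/F_-=\tilde F_+/\tilde F_-$, so $U=\tilde U$. Comparing
singularities, we find that the pairs $(\mu_m,\ep_m)$ with $\mu_m\notin E$ are
the same for both potentials. It remains to consider an open gap $G_n$ for
which $\mu_n$ and $\tilde\mu_n$ are both endpoints. For $m\ne n$, $h_n$ takes
the same value at the two ends of $G_m$. So all terms with $m\ne n$ in
\eqref{angle} agree modulo $2\pi$, and $h_n(\mu_n)=h_n(\tilde\mu_n)$ modulo
$2$. As $h_n(\lm_n^-)=1$ and $h_n(\lm_n^+)=0$, we get $\mu_n=\tilde\mu_n$.
\end{proof}

\begin{lem}\label{inj}
If $\Psi(u)=\Psi(\tilde u)$, then $u=\tilde u$.
\end{lem}

\begin{proof}
By Proposition~\ref{abel}, the even functions $b$ and $\tilde b$ of
exponential type have the same zeros. Hadamard's theorem gives
$\tilde M_{12}=cM_{12}$ with $c>0$. The functions $M_{11}$ and
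$\tilde M_{11}$ agree at all $\mu_m$, by \eqref{sign} and because
$M_{11}(0)=e^{[u]}$. Hence
\[
 \m_+-c\,\tilde\m_+=(\tilde M_{11}-M_{11})/M_{12}
\]
is entire, odd, and real on $\R$. By Stieltjes inversion, the Herglotz
functions $\m_+$ and $c\,\tilde\m_+$ have the same representing measure. Their
difference is thus a multiple of $\lm$, and it vanishes by
Lemma~\ref{mgrowth}.

Let $V=W+[u]x$. The substitution $Z=(e^{-[u]x}Y_1,e^{[u]x}Y_2)$ turns
\eqref{sys} into the canonical system \eqref{can}, whose Weyl function is
$\m_+$. Adding $\frac12\log c$ to $\tilde V$ multiplies $\tilde\m_+$ by $c$.
So Lemma~\ref{debranges} gives $V=\tilde V+\frac12\log c$ on $(0,\infty)$.
Differentiating, we obtain $u=\tilde u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coord}]
Combine Lemmas~\ref{thcont} and~\ref{inj}. At points with $\gamma_n=0$, the
weak continuity of $z_n$ follows from $|z_n|=\gamma_n$.
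\end{proof}

\section{Proof of Theorem \ref{freq}}

We begin with the frequency formula of \cite[Section 5]{KM}, written in real
form. Since our angles are built from different Dirichlet data, we include a
derivation.

\begin{lem}\label{linear}
Let $u$ be a finite gap potential with $\gamma_n>0$, $n\ge1$. Along
$\Sc^\#(t)u$ the angle $\theta_n$ moves with the constant speed
\begin{equation}\label{om}
 \omega_n^\#=(2n\pi)^3+24\int_0^\infty a\,v^2\,dh_n .
\end{equation}
\end{lem}

\begin{proof}
The function $q=u'+u^2$ solves $q_t=-q_{xxx}+6qq_x-6\|u\|_0^2q_x$. This is the
compatibility condition of $-y''+qy=zy$ and
$y_t=-q_xy+(4z+2q-6\|u\|_0^2)y_x$. Hence $\HM_t=[\mathsf B,\HM]$, where
$\mathsf B$ is traceless and
\[
 \mathsf B_{12}(z)=\beta(z):=4z+2q(t,0)-6\|u\|_0^2 .
\]
Let $G_m$, $m\ge1$, be open. Put $\nu=\mu_m^2$ and
$\sigma=(\HM_{22}-\HM_{11})(\nu)=2(-1)^m\ep_m\sinh v(\mu_m)$. Regard $\Delta$
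as a function of $z=\lm^2$. The point $(\nu,\sigma)$ moves smoothly on the
oval $\sigma^2=\Delta^2-4$ above the gap. Differentiating $\HM_{12}(\nu)=0$
gives Dubrovin's equation
\begin{equation}\label{dub}
 \frac{d\nu}\sigma=-\frac{\beta(\nu)}{\partial_z\HM_{12}(\nu)}\,dt .
\end{equation}
Where $\sigma=0$, the left side means $d\sigma/(\Delta\partial_z\Delta)$. The
equation remains true there, since then $\sigma_t=-2\beta\HM_{21}$ and
$\Delta\partial_z\Delta=2\HM_{21}\partial_z\HM_{12}$.

Let $H$ be holomorphic in $\C_+$ with $\Re H=h_n$. Along the bands $dH$ is
imaginary, and along the gaps $dH=dh_n$. By reflection, $H$ is holomorphic
near $\lm=\infty$, so $H'=O(\lm^{-2})$. Define $\psi$ on
$\C\setminus[0,\infty)$ by
\[
 \psi(z)\,dz=-2i\sin k\;dH .
\]
It has real boundary values on $\R$ and is bounded near the band edges. So it
is entire. It vanishes at the collapsed gaps with $m\ge1$. On $G_m$ we have
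$-2i\sin k=2(-1)^m\sinh v$. Thus $\ep_mh_n(\mu_m)$, taken modulo $2$, is a
smooth function on the oval with differential $\psi(\nu)\,d\nu/\sigma$. By
\eqref{dub} and the residue theorem, for large $R$,
\[
 \dot\theta_n=-\frac1{2i}\oint_{|z|=R^2}\frac{\beta\psi}{\HM_{12}}\,dz
 =\int_{C_R}\frac{\beta\sin k}{\HM_{12}}\,dH .
\]
Here $C_R$ is the upper semicircle from $R$ to $-R$ in the $\lm$-plane. By
\eqref{asym},
\[
 \frac{\beta\sin k}{\HM_{12}}=4\lm^3-6\|u\|_0^2\lm+O(\lm^{-1})
 =4k^3+O(\lm^{-1}).
\]
The error term contributes $O(R^{-2})$. We move the integral of $4k^3dH$ to
the real axis, take real parts, and let $R\to\infty$. The bands do not
contribute, and we obtain
\[
 \dot\theta_n=-4\sum_{m\in\Z}\int_{G_m}\big((m\pi)^3-3m\pi v^2\big)\,dh_n .
\]
The integral $\int_{G_m}dh_n$ equals $\mp1$ for $m=\pm n$ and vanishes
otherwise. Since $v$ and $h_n$ are even, \eqref{om} follows.
\end{proof}

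Fix $\phi\in C_c^\infty(-2,2)$ with $\phi=1$ on $[-1,1]$. On $[0,\infty)$ put
$\chi_1=\phi$ and $\chi_N(\xi)=\phi(\xi/N)-\phi(2\xi/N)$ for $N\ge2$. For any
$u\in H^{-1/2}$ let $av^2$ denote the function equal to $m\pi v^2$ on $G_m$
and to zero on $E$. On $\R$ we have
$v^2=(\operatorname{arcosh}\max(1,|\Delta|/2))^2$, which is a Lipschitz
function of $\Delta$. So $av^2$ is locally Lipschitz, uniformly on balls of
$H^{-1/2}$, and it depends weakly continuously on $u$, locally uniformly in
$\xi$. Together with Lemma~\ref{hcont}, this shows that the moments
\[
 \Omega_{n,N}=-\int_0^\infty h_n\,(\chi_Nav^2)'\,d\xi
\]
are weakly continuous on $\{\gamma_n>0\}$. Formula \eqref{om} becomes
\begin{equation}\label{series}
 \omega_n^\#=(2n\pi)^3+24\sum_N\Omega_{n,N}.
\end{equation}

\begin{prop}\label{key}
If $u\in H^{-1/2}$, $\gamma_n>0$, and $N>32(1+\lm_n^+)$, then
\[
 |\Omega_{n,N}|\lesssim A(N)^2 .
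\]
\end{prop}

\begin{proof}
Both sides are continuous in $u$, so we may assume that $u$ is a finite gap
potential. Write $h=h_n$ and $\chi=\chi_N$, extended by zero to $\R$, so that
$\Omega_{n,N}=\int\chi av^2\,dh$. The form $av^2\,dv$ has integral zero over
each gap. To exploit this, we approximate $h$ by a slowly varying multiple of
$v$.

Put $I=NA(N)\lesssim N$ and $J=[N/8,8N]$. By Lemma~\ref{vbounds} and
\eqref{hdecay},
\begin{equation}\label{local}
 \|v\|_{L^1(J)}\lesssim I,\quad\|v\|_{L^\infty(J)}\lesssim I^{1/2},\quad
 \|v\|_{L^2(J)}+N^2\|h\|_{L^2(J)}\lesssim I^{3/4}.
\end{equation}
Let $\eta$ be a smooth cutoff at scale $N$ that is supported in $[N/4,4N]$ and
equals $1$ on $[N/2,2N]\supset\operatorname{supp}\chi$. With $T_J$ as in
\eqref{T}, define
\[
 F=\eta\,T_Jh,\qquad e=\eta h-Fv .
\]
Then $e\in\X$ is supported in $[N/4,4N]$ and vanishes on $E$. From
$\|h\|_{L^1}\lesssim1$ and \eqref{poisson} we get
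\begin{equation}\label{Fb}
 |F^{(l)}|\lesssim N^{-2-l}\quad(0\le l\le3),\qquad
 T_Jv\lesssim A(N)/N\lesssim I^{1/2}/N\quad\text{on }[N/4,4N].
\end{equation}

\emph{The energy of $e$.} On $\R\setminus E$ we have $\Lambda h=0$ and
$\Lambda v=1$. So on this set, by Lemma~\ref{half}(iii),
\begin{align*}
 \Lambda e&=[\Lambda,\eta]h-F-[\Lambda,F]v\\
 &=[\Lambda,\eta](\one_Jh)-[\Lambda,F](\one_Jv)-F\,T_Jv .
\end{align*}
Multiply by $e$ and integrate. The commutator bound of the same lemma,
\eqref{local}, and \eqref{Fb} yield
\[
 \En(e)\lesssim N^{-3}\big(I^{3/4}\|e\|_{L^2}+I^{1/2}\|e\|_{L^1}\big).
\]
By Lemma~\ref{half}(ii), $\int_{\R\setminus E}e^2/v\le\En(e)$. With
\eqref{local} this gives $\|e\|_{L^2}\lesssim I^{1/4}\En(e)^{1/2}$ and
$\|e\|_{L^1}\lesssim I^{1/2}\En(e)^{1/2}$. Therefore
\begin{equation}\label{Ee}
 \En(e)^{1/2}\lesssim N^{-3}I .
\end{equation}

\emph{The energy of $\chi av^2$.} For $\xi\in\operatorname{supp}\eta$ and
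$\xi'\in\R$ we have
$(\eta(\xi)-\eta(\xi'))^2/(\xi-\xi')^2\lesssim(N^2+\xi'^2)^{-1}$. Hence
\eqref{ims}, \eqref{torsion}, and \eqref{poisson} give
\[
 \En(\eta v)\lesssim\int\eta^2v\,d\xi+\|v\|_{L^1(J)}\,A(N)/N\lesssim I .
\]
By Lemma~\ref{vbounds}(iii), $a(2N)\lesssim N$. Let $\tilde a$ be $\Re k$
truncated to the range $[0,a(2N)]$. On $[0,2N]\times(0,2N]$ we have
$\Im k\lesssim N$. Since $k$ is univalent, the Dirichlet integral of
$\tilde a$ over this square is at most the area of a rectangle with sides
$\lesssim N$. Thus $\chi(\Re\lm)\phi(\Im\lm/N)\tilde a(\lm)$ is an extension
of $\chi a$ to $\C_+$ with Dirichlet integral $\lesssim N^2$. By Dirichlet's
principle, $\En(\chi a)\lesssim N^2$. Since $\chi av^2=(\chi a)(\eta v)^2$,
Lemma~\ref{half}(i) gives
\begin{equation}\label{Eav}
 \En(\chi av^2)^{1/2}\lesssim NI .
\end{equation}

\emph{Conclusion.} On the support of $\chi$ we have $h=Fv+e$. On each gap $a$
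is constant, and $v$ vanishes at the endpoints. Integrating by parts gap by
gap, we find
\[
 \Omega_{n,N}=\int av^3\Big(\chi F'-\frac13(\chi F)'\Big)d\xi
 +\int\chi av^2\,de .
\]
The first integral is $O(N\cdot I^2\cdot N^{-3})$ by \eqref{local} and
\eqref{Fb}. The second is $O(NI\cdot N^{-3}I)$ by Lemma~\ref{half}(i),
\eqref{Ee}, and \eqref{Eav}. Both bounds equal $A(N)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{freq}]
Define $\omega_n^\#$ on $\{\gamma_n>0\}$ by \eqref{series}. Each term is
continuous and depends only on $\Delta$. By Propositions~\ref{key}
and~\ref{AQ}, $|\Omega_{n,N}|\lesssim Q(N)$ for large $N$, uniformly on balls.
The series $\sum_NQ(N)$ converges uniformly on compact subsets of $H^{-1/2}$.
So $\omega_n^\#$ is norm continuous. Lemma~\ref{linear} gives the remaining
assertion.
\end{proof}

\section{Proof of Theorem \ref{main}}

For $t\in\R$ and $u\in H^{-1/2}$ put
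\[
 \Psi_t(u)=\big([u],\Delta,(e^{it\omega_n^\#}z_n)_{n\ge1}\big),
\]
where the $n$th entry is zero if $\gamma_n=0$. By Theorems~\ref{coord}
and~\ref{freq}, $\Psi_t(u)$ is continuous on $\R\times H^{-1/2}$. At points
with $\gamma_n=0$ this only uses $|z_n|=\gamma_n$. For finite gap potentials,
\begin{equation}\label{conj}
 \Psi(\Sc^\#(t)u)=\Psi_t(u).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
(i) Let $u\in H^s$, and choose finite gap potentials $u_j\to u$ in $H^s$. By
Corollary~\ref{compact}, the sequence $\Sc^\#(t)u_j$ has a limit point in
$H^s$. By \eqref{conj}, $\Psi$ maps this point to $\Psi_t(u)$. Since $\Psi$ is
one-to-one, we may take \eqref{conj} as the definition of
$\Sc^\#(t)u\in H^s$.

Now let $(t_j,u_j)\to(t,u)$ be any convergent sequence in $\R\times H^s$.
Again by Corollary~\ref{compact}, the points $\Sc^\#(t_j)u_j$ lie in a compact
subset of $H^s$. Each limit point has image $\Psi_t(u)$ under $\Psi$, and so
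equals $\Sc^\#(t)u$. Thus $\Sc^\#$ is jointly continuous. This implies
continuity of the solution map into $C([-T,T],H^s)$.

By the density in (F1), $\Sc^\#$ agrees on $L^2$ with the flow of \cite{KT}.
In particular it agrees with the classical flow on smooth data, so its orbits
are solutions in the sense of the introduction. Density also gives uniqueness
of the extension. The group property holds because the frequencies depend only
on $\Delta$.

(ii) The bound is part of Corollary~\ref{compact}, which also shows that the
closure $K$ of an orbit is compact. Hence $\Psi|_K$ is a homeomorphism onto
its image. Let $\Gamma$ be the closure of the one parameter subgroup
$t\mapsto(e^{it\omega_n^\#})_{n:\gamma_n>0}$ in a product of circles. Rotating
the $z_n(u)$ by elements of $\Gamma$ and applying $\Psi^{-1}$ defines a
continuous map $\Gamma\to K$. The solution is the composition of this map with
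the one parameter subgroup. As $\Gamma$ is a compact group, the solution is
almost periodic.

(iii) Fix $y\in\T$. Let
$u_j=\sum_{|m|<j}\hat u_me^{2\pi imx}+c_j\cos(2\pi jx)$, where
$0\le c_j^2\le1/(3|t|)$ is chosen so that $6t\|u_j\|_0^2=y$ modulo $1$. Since
$s<0$, $u_j\to u$ in $H^s$. By (i) and \eqref{gauge},
\[
 \Sc(t)u_j\to(\Sc^\#(t)u)(\,\cdot+y).
\]
The map $\Sc^\#(t)$ is bijective and fixes the constants. So $\Sc^\#(t)u$ is
nonconstant, and the limit depends on $y$.
\end{proof}

\section{Proof of Theorem \ref{sharp}}\label{s:sharp}

The angles are weakly continuous, but the frequencies are not. A distant pair
of gaps of critical size shifts them by an amount that does not tend to zero.

\begin{prop}\label{shift}
Let $u$ be a finite gap potential with $\gamma_n>0$, $n\ge1$, and let
$\ell>0$. There are finite gap potentials $u_j\wto u$ such that
\[
 \omega_n^\#(u_j)\to\omega_n^\#(u)-\frac{12n}\pi\,\ell^4 .
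\]
\end{prop}

\begin{proof}
In this proof, constants may depend on $u$, $n$, and $\ell$. For large $j$,
use (F3) to choose $u_j$ with the same mean and heights as $u$, except that
the $j$th height is $\ell\sqrt j$. The Dirichlet data will be fixed below.
Unlabelled spectral quantities refer to $u_j$.

\emph{Position of the gaps.} On an open gap,
$\Lambda(\one_{G_m}v)=1+T_{G_m}v\ge1$. So $\gamma_m\le2\max_{G_m}v$ by
Lemma~\ref{half}(iv). Inside the bands $\Lambda v\le0$, because $v$ attains
its minimum there. Thus $a'\ge1$ on $E$, and each band has length at most
$\pi$. Hence all open gaps other than $G_{\pm j}$ lie in a fixed interval
$[-L,L]$, and $\lm_j^-\le j\pi+O(1)$. On $(\lm_j^+,\infty)$ the function
$a(\xi)-\xi$ increases to $0$, so $\lm_j^+\ge j\pi$. Writing
$G_j=[\tau-\rho,\tau+\rho]$, we have shown that
\[
 \rho\le\ell\sqrt j,\qquad\tau=j\pi+O(\sqrt j),\qquad
 \int_{G_j}v\,d\xi=O(j).
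\]

\emph{Weak convergence.} By \eqref{poisson},
$A(\ka)\lesssim\ka^{-1}+\ka j/(\ka^2+j^2)$. The second inequality of
Proposition~\ref{AQ} and \eqref{norm} show that $(u_j)$ is bounded in
$H^{-1/2}$. Let $\tilde u$ be a weak limit point. Its Lyapunov exponent
vanishes on $\R\setminus[-L,L]$. So $A(\ka,\tilde u)$ and $Q(\ka,\tilde u)$
are $O(1/\ka)$, which means that $\tilde u\in L^2$. Thus $\tilde u$ is a
finite gap potential with the same mean and heights as $u$. By (F3) it has the
same discriminant. Therefore $\Delta(\cdot,u_j)\to\Delta(\cdot,u)$, whatever
the Dirichlet data of $u_j$ are.

We now choose these data so that $\mu_m(u_j)\to\mu_m(u)$ and
$\ep_m(u_j)=\ep_m(u)$ for each $m$. Then every weak limit point has the same
image under $\Psi$ as $u$. By Theorem~\ref{coord}, $u_j\wto u$. Since the
moments $\Omega_{n,N}$ are weakly continuous,
\begin{equation}\label{split}
 \omega_n^\#(u_j)=\omega_n^\#(u)+o(1)+24j\pi\int_{G_j}v^2\,dh_n .
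\end{equation}

\emph{The distant gap.} Write $h=h_n$, $T=T_{G_j}$, and
$w(\xi)=(\rho^2-(\xi-\tau)^2)^{1/2}$. Inside $G_j$,
\[
 \Lambda(\one_{G_j}v)=1+Tv,\qquad\Lambda(\one_{G_j}h)=Th .
\]
There $Tv=O(j^{-1})$ and $(Tv)'=O(j^{-2})$. By Lemma~\ref{half}(iv),
\[
 v=\big(c_j+O(j^{-3/2})\big)w\ \text{ on }G_j,\qquad
 c_j=1+Tv(\tau)=1+O(j^{-1}).
\]
In particular $\rho=\ell\sqrt j\,(1+o(1))$. Next, by \eqref{torsion} and
\eqref{hharm},
\[
 \int_\R h\,d\xi=\int_\R h\,a'\,d\xi+\int_\R v\,\Lambda h\,d\xi=2\pi n .
\]
By \eqref{hdecay}, the gaps $G_{\pm j}$ contribute only $O(1/j)$ to this
integral. The rest comes from $[-L,L]$. Hence
\[
 Th(\tau)=O(j^{-2}),\qquad(Th)'(\tau)=-\frac{4n+o(1)}{(j\pi)^3},\qquad
 (Th)''=O(j^{-4})\ \text{ on }G_j .
\]
Applying Lemma~\ref{half}(iv) once more, we obtain on $G_j$
\[
 h=\frac{Th(\tau)}{c_j}\,v+\frac12(Th)'(\tau)\,(\xi-\tau)\,w+O(j^{-3})\,w .
\]
The first term contributes nothing to $\int_{G_j}v^2\,dh$. By (F2), $v^2$ has
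total variation $O(j)$ on $G_j$. So after an integration by parts, the last
term contributes $O(j^{-3/2})$. Finally,
$\int_{G_j}w^2\,d((\xi-\tau)w)=\frac23\int_{G_j}w^3\,d\xi=\frac\pi4\rho^4$.
Altogether
\[
 \int_{G_j}v^2\,dh=-\frac{n\ell^4+o(1)}{2\pi^2j},
\]
and the claim follows from \eqref{split}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $u$ be a nonconstant finite gap potential. Then $\gamma_n>0$ for some
$n\ge1$. Otherwise, by (F3), $u$ and the constant $[u]$ would have the same
image under $\Psi$. Choose $\ell$ with $12n\ell^4t/\pi\notin2\pi\Z$, and take
$u_j$ from Proposition~\ref{shift}. The embedding $H^{-1/2}\subset H^s$ is
compact, so $u_j\to u$ in $H^s$. By Theorems~\ref{coord} and~\ref{freq},
\[
 \theta_n(\Sc^\#(t)u_j)\to\theta_n(\Sc^\#(t)u)-12n\ell^4t/\pi\mod2\pi .
\]
The sequence $\Sc^\#(t)u_j$ is bounded in $H^{-1/2}$. If it converged to
$\Sc^\#(t)u$ in $\mathcal D'(\T)$, it would converge weakly. This would
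contradict the weak continuity of $\theta_n$.
\end{proof}

\appendix

\section{Exponential integrability in $H^{1/2}$}

The following is a periodic form of an inequality of Ozawa \cite{Oz}.

\begin{lem}\label{exp}
If $\|f\|_{1/2}\le R$, then $\|\sinh f\|_0\le C_R\|f\|_0$.
\end{lem}

\begin{proof}
Let $f\ne0$, $p>2$, and $L=\|f\|_{1/2}^2/\|f\|_0^2\ge1$. Then
$\sum(L+|m|)|\hat f_m|^2\le2\|f\|_{1/2}^2$ and
$\sum(L+|m|)^{-p/(p-2)}\le pL^{-2/(p-2)}$. By the inequalities of
Hausdorff--Young and H\"older,
\[
 \|f\|_{L^p}\le\sqrt{2p}\,L^{-1/p}\|f\|_{1/2}
 \le\sqrt{2p}\,\|f\|_0^{2/p}R^{1-2/p}.
\]
Insert this in $\sinh^2f=\sum_{l\ge1}2^{2l-1}f^{2l}/(2l)!$.
\end{proof}

\section{The half Laplacian}\label{a:half}

For real functions on $\R$ let
\[
 \Lambda f(x)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{f(x)-f(y)}{(x-y)^2}\,dy,
 \qquad
 \En(f)=\frac1{2\pi}\iint\frac{(f(x)-f(y))^2}{(x-y)^2}\,dx\,dy .
\]
The operator $\Lambda$ has symbol $|\xi|$, and $-\Lambda f$ is the upward
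normal derivative of $\Po f$. Moreover $\En(f)=\int f\Lambda f$ is the
Dirichlet integral of $\Po f$. Let $\X$ be the algebra of compactly supported
functions in $W^{1,3/2}(\R)$. For $f\in\X$ we have $\Lambda f\in L^{3/2}$ and
$\En(f)<\infty$.

The integral formulas give the inequality of \cite{CC},
\begin{equation}\label{cordoba}
 2f\Lambda f\ge\Lambda(f^2)\qquad\text{for smooth bounded }f .
\end{equation}
They also give, for $\eta,f\in\X$,
\begin{equation}\label{ims}
 \En(\eta f)=\int\eta^2f\Lambda f\,dx
 +\frac1{2\pi}\iint\frac{(\eta(x)-\eta(y))^2}{(x-y)^2}f(x)f(y)\,dx\,dy .
\end{equation}
For an interval $J$ and $x$ in its interior put
\begin{equation}\label{T}
 T_Jf(x)=\frac1\pi\int_{\R\setminus J}\frac{f(y)}{(x-y)^2}\,dy
 =-\Lambda(\one_{\R\setminus J}f)(x).
\end{equation}
The following facts are standard.

\begin{lem}\label{half}
\begin{enumerate}
\item[(i)] For $f_1,f_2\in\X$ we have
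$|\int f_1\,df_2|\le\En(f_1)^{1/2}\En(f_2)^{1/2}$ and
\[
 \En(f_1f_2)^{1/2}\le\|f_1\|_{L^\infty}\En(f_2)^{1/2}
 +\|f_2\|_{L^\infty}\En(f_1)^{1/2}.
\]
\item[(ii)] Let $0\le v\in\X$ with $\Lambda v=1$ on $\{v>0\}$. If $e\in\X$
vanishes on $\{v=0\}$, then $\int_{\{v>0\}}e^2/v\le\En(e)$.
\item[(iii)] Let $F$ be smooth and supported in $[N/4,4N]$, with
$|F^{(l)}|\le KN^{-l}$ for $0\le l\le3$. Then $[\Lambda,F]$ has norm at most
$CK/N$ on $L^2(\R)$. For $J=[N/8,8N]$,
\[
 [\Lambda,F]f=[\Lambda,F](\one_Jf)+F\,T_Jf .
\]
\item[(iv)] Let $f$ be continuous on $\R$, smooth in $(-\rho,\rho)$, and zero
elsewhere. Put $w=(\rho^2-x^2)_+^{1/2}$. If $\Lambda f\ge c_0+c_1x$ on
$(-\rho,\rho)$, then $f\ge(c_0+\frac12c_1x)w$. The same holds with both
inequalities reversed.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Use Plancherel's theorem for the first inequality and the double integral
for the second.

(ii) For $\delta>0$ put $v_\delta=v+\delta$. Then
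\[
 (v(x)-v(y))\Big(\frac{e(x)^2}{v_\delta(x)}-\frac{e(y)^2}{v_\delta(y)}\Big)
 \le(e(x)-e(y))^2 .
\]
So $\int(e^2/v_\delta)\Lambda v\le\En(e)$. Now let $\delta\to0$.

(iii) Since $||\xi|-|\xi'||\le|\xi-\xi'|$, the norm is at most
$C\int|\xi\hat F(\xi)|\,d\xi\le CK/N$. The identity follows from \eqref{T} and
$F\one_{\R\setminus J}=0$.

(iv) The Poisson extensions of $w$ and $xw$ are the imaginary parts of
$\sqrt{\lm^2-\rho^2}-\lm$ and $\lm\sqrt{\lm^2-\rho^2}-\lm^2$. Hence
$\Lambda w=1$ and $\Lambda(xw)=2x$ on $(-\rho,\rho)$. We may therefore assume
$c_0=c_1=0$. At a negative minimum of $f$ we would have $\Lambda f<0$.
\end{proof}

\section{Two uniqueness theorems}

A holomorphic function on a half plane is of \emph{bounded type} if it is a
quotient of bounded holomorphic functions. These functions form an algebra. It
contains the Herglotz functions and their square roots, and also $e^\Phi$
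whenever $\Re\Phi$ is a difference of nonnegative harmonic functions.

\begin{lem}\label{krein}
Let $X$ be entire and of bounded type in the upper and lower half planes. If
$X(i\ka)\to0$ as $\ka\to\pm\infty$, then $X=0$.
\end{lem}

\begin{proof}
By Krein's theorem \cite[Lecture 16]{Le}, a nonzero entire function of bounded
type in both half planes is of exponential type. Its type is the larger of the
two numbers $\limsup_{\ka\to\infty}\ka^{-1}\log|X(\pm i\ka)|$. So $X$ has type
zero. By the Phragm\'en--Lindel\"of principle, a function of type zero that is
bounded on a line is constant.
\end{proof}

For real $V$ with $e^{\pm2V}\in L^1_{\rm loc}[0,\infty)$ consider
\begin{equation}\label{can}
 Z_1'=\lm e^{-2V}Z_2,\qquad Z_2'=-\lm e^{2V}Z_1 .
\end{equation}
This is a canonical system with Hamiltonian
$\mathcal H=\operatorname{diag}(e^{2V},e^{-2V})$. It is in the limit point
case at infinity, since $\operatorname{tr}\mathcal H\ge2$. Its Weyl function
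is $Z_2(0)/Z_1(0)$, $\lm\in\C_+$, where $Z$ is a nontrivial solution with
$\int_0^\infty Z^*\mathcal HZ\,dx<\infty$.

\begin{lem}\label{debranges}
The Weyl function of \eqref{can} determines $V$ almost everywhere.
\end{lem}

\begin{proof}
By de Branges' theorem \cite{dB}, \cite[Chapter 5]{Re}, two limit point
Hamiltonians with the same Weyl function satisfy
$\tilde{\mathcal H}=\varphi'\,\mathcal H\circ\varphi$ for an increasing,
locally absolutely continuous bijection $\varphi$ of $[0,\infty)$. Here both
determinants equal one, so $\varphi'=1$.
\end{proof}

\end{document}
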